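\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{claim}[equation]{Claim}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\x}{\boldsymbol x}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title{On the classification of algebraically integrable bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A body $K\subset\R^d$ is called algebraically integrable if the volume cut off from it by a hyperplane depends algebraically on the hyperplane. Arnold asked for all such bodies with smooth boundary. There are none in even dimensions, and the convex ones are ellipsoids. We will prove that, without convexity, the problem is still finite in every dimension. Each component of $\partial K$ has degree and total Betti number at most $2^{d-1}$, and its equation is characterized by finitely many explicit polynomial conditions. In $\R^5$ we will obtain the complete list: the components are the ellipsoids and the projective images of the Dupin cyclides $\Sp^2\times\Sp^2$.
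\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Lemma XXVIII of Newton's \emph{Principia} \cite{New} says that the area which a line cuts off from a smooth oval is never an algebraic function of the line. In three dimensions the opposite behavior had been known since Archimedes: the volume of a spherical cap is a polynomial in its height. The same is true for ellipsoids in every odd dimension.

\begin{definition}
A \emph{smooth body} is a compact $d$-dimensional $C^\infty$ submanifold with boundary $K\subset\R^d$, $d\geq2$. It is \emph{algebraically integrable} if the function
$$V_K(\xi,t)=\mathrm{vol}(\{x\in K:\xi\cdot x\leq t\}),\quad\xi\in\R^d\setminus\{0\},\ t\in\R,$$
satisfies $\Phi(\xi,t,V_K(\xi,t))=0$ for some non-zero polynomial $\Phi$.
\end{definition}

Arnold \cite[1987-14, 1988-13, 1990-27]{Arn} asked which smooth bodies have this property. The even dimensions were settled by Vassiliev in 2015.

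\begin{theorem}[{\cite[Theorem~1 and Remark~1]{Vas15}}]\label{thm:vas}
If a smooth body $K\subset\R^d$ is algebraically integrable, then $d$ is odd and $\partial K$ is semialgebraic.
\end{theorem}

In odd dimensions, most of the progress has concerned convex bodies. Agranovsky \cite{Agr} proposed to study bodies for which $V_K$ is a polynomial in $t$, and Koldobsky, Merkurjev, and Yaskin \cite{KMY} proved that these are ellipsoids. Yaskin and Zawalski \cite{YZ} showed that for symmetric convex bodies the polynomials may be replaced by any finite-dimensional space of functions. They also asked whether any algebraic relation of a separated form forces a smooth domain to be an ellipsoid. The convex case of Arnold's problem was solved very recently by Shan.

\begin{theorem}[{\cite[Theorem~1.2]{Sha}}]\label{thm:shan}
A smooth convex body in $\R^d$, $d$ odd, is algebraically integrable if and only if it is an ellipsoid.
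\end{theorem}

For non-convex bodies the literature offers local obstructions \cite{AV,Art} and some candidates. Vassiliev \cite{Vas20} showed that the volume function of a tube around an even-dimensional sphere in an odd-dimensional space has finitely many branches. He conjectured that it is algebraic, and suggested iterated tubes as further examples. These results put no bound on the degree or the topology of the boundary. We refer to \cite{ABKVY} for a survey.

\section{Statement of the results}

Our first theorem bounds the complexity of an algebraically integrable body in terms of the dimension alone.

\begin{theorem}\label{thm:A}
A smooth body $K\subset\R^d$ is algebraically integrable if and only if each component $M$ of $\partial K$ lies on a hypersurface $F(1,x)=0$, where $F(x_0,\ldots,x_d)$ is an irreducible homogeneous polynomial such that
$$\deg F\leq2^{d-1}$$
and the partial derivatives of $\log F$ of order $(d+1)2^{d-2}$ are linearly dependent over $\C$. In this case the Betti numbers of $M$ add up to at most $2^{d-1}$. Up to homeomorphisms of $\R^d$, there are only finitely many algebraically integrable smooth bodies with connected boundary.
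\end{theorem}

The linear dependence is expressed by the vanishing of finitely many determinants in the coefficients of $F$. So in each dimension Arnold's problem is governed by one finite system of polynomial equations. In $\R^3$ only ellipsoids occur (see the remark after Proposition~\ref{prop:dual}). Our second theorem solves the problem in the next odd dimension.

\begin{definition}[{cf. \cite{CR}}]
A \emph{Dupin cyclide of type $(2,2)$} is the image in $\R^5$ of a product $\Sp^2(r)\times\Sp^2(\sqrt{1-r^2})\subset\Sp^5$, $0<r<1$, under the stereographic projection from a point of $\Sp^5$ outside the product.
\end{definition}

\begin{theorem}\label{thm:B}
A smooth body $K\subset\R^5$ is algebraically integrable if and only if each component of $\partial K$ is an ellipsoid or a projective image of a Dupin cyclide of type $(2,2)$.
\end{theorem}

Vassiliev's tubes around $\Sp^2$ in $\R^5$ are bounded by such cyclides. By the theorem, the boundary of a ball in $\R^5$ with two or more handles attached is never algebraically integrable, however it is embedded.

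We do not obtain a list for $d\geq7$. We will see that the product of $(d-1)/2$ copies of $\Sp^2$ occurs in $\R^d$, so an exponential bound on the Betti numbers is unavoidable. Only the base of the exponential is left open.

\begin{question}
Can $2^{d-1}$ be replaced by $2^{(d-1)/2}$ in Theorem~\ref{thm:A}, as it can for $d=3$ and $d=5$?
\end{question}

\section{Definitions and basic concepts}

\begin{notation}
We write $\x=(x_0,\ldots,x_d)$ and identify $\R^d$ with $\{x_0=1\}$. A \emph{form} is a homogeneous polynomial. A covector $\zeta=(\zeta_0,\xi)$ is also regarded as the affine function $\zeta(x)=\zeta_0+\xi\cdot x$, and we put $t=-\zeta_0$. For a measure $\mu$, we denote by $\mu_\xi$ its image on the $t$-axis under $x\mapsto\xi\cdot x$. We write $\ind_K$ for the indicator function and $\chi$ for the Euler characteristic.
\end{notation}

\subsection{Semialgebraic geometry}

Our reference is \cite{BCR}. A compact $C^\infty$ hypersurface $M\subset\R^d$ on which a non-zero polynomial vanishes is semialgebraic and real analytic. If $M$ is connected, its Zariski closure $X\subset\C\mathbb P^d$ is defined by a real form $F$ irreducible over $\C$, which we call the \emph{equation} of $M$. Since $M$ has points of non-zero curvature, the dual variety $Y$ of $X$ is an irreducible hypersurface. The \emph{conormal variety} is the closure of the set of pairs formed by a smooth point of $X$ and its tangent hyperplane. By biduality it is also the conormal variety of $Y$, and it is birational to both $X$ and $Y$.

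Let $M\subset\R^n$ be any compact analytic submanifold of positive dimension. For almost every $\xi$, the function $\xi\cdot x$ is a Morse function on $M$ whose critical points avoid a prescribed null set. Its critical values are also distinct, because the gradient in $\xi$ of a critical value is the critical point. We call such directions \emph{generic}.

\subsection{Modules over the Weyl algebra}

Let $\mathcal D$ be the algebra of differential operators in $\x$ with polynomial coefficients. For an irreducible form $F$, let $\mathcal L_F$ be the submodule of $\C[\x,1/F]/\C[\x]$ generated by the classes of $\partial_iF/F$, $0\leq i\leq d$.

\begin{theorem}[{Kashiwara \cite{Bry85,BK}; see also \cite[\S1]{Tor}}]\label{thm:simple}
The module $\mathcal L_F$ is simple and regular holonomic. Its de Rham complex is the intersection complex of the cone $\{F=0\}$.
\end{theorem}

Every non-zero submodule of $\C[\x,1/F]/\C[\x]$ contains a non-zero class of the form $\psi\,\partial_iF/F$, and hence contains $\mathcal L_F$.

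\begin{definition}
An element of a $\mathcal D$-module is \emph{torsion} if it is annihilated by $R(\partial)$ for some non-zero polynomial $R$. An irreducible form $F$ is \emph{admissible} if $R(\partial)\log F=0$ for some non-constant form $R$.
\end{definition}

If $R(\partial)\omega=0$, then $R(\partial)^2x_i\omega=0$. Thus the torsion elements form a submodule. By simplicity and homogeneity, $F$ is admissible if and only if one non-zero element of $\mathcal L_F$ is torsion, and then all are. Admissibility is invariant under linear changes of $\x$.

\begin{lemma}\label{lem:real}
Let $F$ be a real irreducible form. Let $C$ be a domain in an open subset of $\R^{d+1}$, bounded there by a non-empty analytic hypersurface contained in $\{F=0\}$. Then $\partial_iF/F\mapsto\partial_i\ind_C$ defines an isomorphism of $\mathcal L_F$ onto the module of distributions $\sum_i\mathcal D\,\partial_i\ind_C$.
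\end{lemma}

\begin{proof}
Near a boundary point where $dF\neq0$ we have $\partial_i\ind_C=\pm\partial_iF\,\delta(F)$, and
\begin{equation}\label{eq:jump}
g/F^{l+1}\longmapsto(-1)^lg\,\delta^{(l)}(F)/l!
\end{equation}
is an injective homomorphism from $\C[\x,1/F]/\C[\x]$ to distributions. Such points are dense in the boundary. A combination of derivatives of $\ind_C$ is a finite sum of multiple layers with analytic densities, so it vanishes if it vanishes near all these points.
\end{proof}

\subsection{Intersection cohomology}

We normalize intersection complexes to be $\C$ in degree zero on the smooth locus. We will use the support conditions, the decomposition theorem and the hard Lefschetz theorem \cite{BBD}. The \emph{Fourier transform} of a $\mathcal D$-module is the same space with $x_i$ renamed $\partial/\partial\zeta_i$ and $\partial_i$ renamed $-\zeta_i$.

\begin{theorem}[{\cite{Bry86,HK}}]\label{thm:fourier}
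Let $\mathcal G$ be the de Rham complex of a regular holonomic $\mathcal D$-module on which the Euler operator acts locally finitely. Then the de Rham complex of its Fourier transform is $\mathcal G^\wedge[d+1]$. Here $\mathcal G^\wedge$ is the Fourier--Sato transform, whose stalk at $\zeta$ is $R\Gamma_c(\{\mathrm{Re}\,\zeta(\x)\leq0\},\mathcal G)$.
\end{theorem}

\subsection{The Radon transform}

Let $\omega$ be a distribution on the cone over an open set $U\subseteq\R^d$, homogeneous of degree $j\in\mathbb Z$, and let $\omega_1$ be its restriction to $U$. We put
$$\mathcal R\omega(\zeta)=\int_U\omega_1(x)\,\delta^{(d+j)}(\zeta(x))\;\mathrm dx,$$
where derivatives of negative order are the primitives supported in $(-\infty,0]$. This is defined for $\xi\neq0$ as long as $\mathrm{supp}\,\omega_1\cap\{\zeta\leq0\}$ stays in a compact subset of $U$. If $\omega_1=\mu$ is a measure and $d+j\geq0$, then $\mathcal R\omega=(-\partial_t)^{d+j}\mu_\xi$. We extend $\mathcal R$ linearly to sums of homogeneous distributions. Then
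\begin{equation}\label{eq:intertwine}
\mathcal R(x_i\omega)=\partial_{\zeta_i}\mathcal R\omega,\qquad\mathcal R(\partial_i\omega)=-\zeta_i\mathcal R\omega,\qquad0\leq i\leq d.
\end{equation}
The first identity is immediate. The second is an integration by parts, in which for $i=0$ one uses $(\partial_0\omega)_1=j\omega_1-x\cdot\nabla\omega_1$ and $s\delta^{(l)}(s)=-l\delta^{(l-1)}(s)$.

\section{Proof of the finiteness theorem}

We begin with two lemmas on measures with piecewise polynomial projections. The use of Hankel matrices in the first one follows Boman \cite{Bom}. For a compactly supported real measure $\mu$ on $\R^n$ and an integer $r\geq0$, consider the Fantappi\`e transform
$$G_r(\zeta)=\int\zeta(x)^{-r-1}\;\mathrm d\mu(x).$$

\begin{lemma}\label{lem:moments}
If $\partial_t^r\mu_\xi$ has finite support for all $\xi$ in a set of positive measure, then $G_r$ is rational. If $G_r$ is rational, then its denominator is a form monic in $\zeta_0$, the support of $\partial_t^r\mu_\xi$ is the set of poles of $t\mapsto G_r(-t,\xi)$ for every $\xi$, and $\mu(\{\xi\cdot x\leq t\})$ is a semialgebraic function of $(\xi,t)$.
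\end{lemma}

\begin{proof}
Up to a constant factor, $G_r(-t,\xi)$ is the Cauchy transform of $\partial_t^r\mu_\xi$. It is rational in $t$ exactly when this distribution has finite support. The coefficients of its expansion in $1/t$ are polynomials in $\xi$, and by Kronecker's criterion rationality means that their Hankel matrix has finite rank. For some $l$, the algebraic condition that the rank is at most $l$ holds on a set of positive measure, and hence identically. Kronecker's criterion over $\R(\xi)$ now shows that $G_r$ is rational.

The denominator is a form monic in $\zeta_0$ because $G_r$ is homogeneous and holomorphic near $(1,0)$. The poles in $t$ and the principal parts at them depend semialgebraically on $\xi$. They determine $\partial_t^r\mu_\xi$, and $r+1$ integrations give the last assertion.
\end{proof}

\begin{definition}
A compact connected analytic semialgebraic submanifold $M\subset\R^n$ of positive dimension will be called \emph{hyperbolic} if every non-degenerate critical point of an affine function on $M$ has even index, and there is a form $P$ such that
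\begin{equation}\label{eq:product}
P(\zeta)=\prod_{p\text{ critical}}\zeta(p)
\end{equation}
whenever $\zeta$ is a Morse function on $M$.
\end{definition}

By Morse theory, $\deg P$ is then equal both to $\chi(M)$ and to the sum of the Betti numbers of $M$.

\begin{lemma}\label{lem:hyperbolic}
Let $M\subset\R^n$ be a compact connected analytic semialgebraic submanifold of dimension $m>0$. Suppose that some $G_r$ is rational for a measure $\mu\neq0$ with an analytic density on $M$. Then $M$ is hyperbolic, and $P$ is the product of the distinct irreducible factors of the denominator of $G_r$.
\end{lemma}

\begin{proof}
Let $P$ be this product, taken monic in $\zeta_0$, and let $\xi$ be generic. We may assume that the density does not vanish at the critical points, and that the roots $t_j$ of $P(-t,\xi)$ are simple and are all poles of $G_r$. The measure $\mu_\xi$ is smooth at regular values, so each $t_j$ is a critical value. By Lemma~\ref{lem:moments},
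$$\int e^{-i\lambda\xi\cdot x}\;\mathrm d\mu=\sum_je^{-i\lambda t_j}p_j\bigl((i\lambda)^{-1}\bigr)$$
with real polynomials $p_j$. By the stationary phase formula, a critical point with value $h$ and index $\iota$ contributes the leading term $c\,i^\iota(i\lambda)^{-m/2}e^{-i\lambda h}$, with $c$ real and non-zero. Comparing the two expressions, we see that $h$ is one of the $t_j$ and that $m$ and $\iota$ are even. Non-degenerate critical points persist under perturbation, so both assertions extend to non-generic directions.
\end{proof}

The proof of Theorem~\ref{thm:A} has three parts. We first replace algebraic integrability by a differential equation for $\log F$. We then show that the dual hypersurface satisfies an equation of the same kind. Finally, we combine these equations with the positivity of integrals of squares to bound both degrees.

\subsection{Deriving the differential equation}

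For convex bodies, the passage from algebraic to polynomial volume functions is due to Shan \cite{Sha}, who uses the semisimplicity of monodromy. Here the simplicity of $\mathcal L_F$ plays that role.

\begin{proposition}\label{prop:criterion}
A smooth body is algebraically integrable if and only if each component of its boundary lies in the zero set of an admissible form.
\end{proposition}

\begin{proof}
Let $C\subset\{x_0>0\}$ be the cone over the body $K$. Suppose first that $\partial K$ is connected and has an admissible equation. By Lemma~\ref{lem:real}, $\ind_C$ is torsion. By \eqref{eq:intertwine}, a non-zero polynomial annihilates $\partial_t^d(\ind_K)_\xi$, so $V_K$ is semialgebraic by Lemma~\ref{lem:moments}. If the boundary is disconnected, $V_K$ is a signed sum of such functions. A semialgebraic function satisfies a non-trivial polynomial equation.

Conversely, let $K$ be algebraically integrable. By Theorem~\ref{thm:vas}, $d=2k+1$ and every component of $\partial K$ has an equation. Fix a component $M$ with equation $F$. Let $P$ be the equation of the dual variety, and let $\psi$ be the product of the equations of components that are not proportional to $F$. The distributions $\psi\,\partial_i\ind_C$ generate a module $\mathcal N\cong\mathcal L_F$.

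Put $h(\xi)=\min_M\xi\cdot x$ and $s=t-h(\xi)$. For a generic direction, the minimum is attained at a point $p$ with $\psi(p)\neq0$, whose tangent hyperplane touches $\partial K$ nowhere else. We work in a small neighborhood $W$ of the corresponding covector, where we may assume that $P/s$ is analytic and has no zeros. Near $p$, the hyperplane cuts out a $2k$-dimensional ball of radius $\sqrt s$ in Morse coordinates. Hence
$$(\ind_K)_\xi=A_1+s_+^kA_2\quad\text{on }W,$$
with $A_1,A_2$ smooth and $A_2\neq0$. It follows that $\mathcal R\ind_C$ and all elements of $\mathcal R\mathcal N$ have on $W$ the form
\begin{equation}\label{eq:layers}
\sum_{l=0}^mc_l(\xi)\delta^{(l)}(s)+b,
\end{equation}
where $b$ is smooth up to the boundary on each side of $s=0$. For $\mathcal R\ind_C$ we have $m=k$ and $c_k\neq0$. The gradient of $s$ is $-(1,p)$, so the leading coefficient for $\psi\,\partial_i\ind_C$ is $\pm\psi(p)\zeta_ic_k$. Multiplying by a power of $P$, we find $\omega\in\mathcal N$ with
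$$\mathcal R\omega=c(\xi)\delta(s)+b\quad\text{on }W,\qquad c\not\equiv0.$$
By simplicity, an element of $\mathcal N$ is determined by its transform on $W$. So it suffices to prove that $b=0$, for then $P(\partial)\omega=0$ and $F$ is admissible.

Suppose that $b$ is non-zero on one side of $s=0$. Restriction of the transform to that side is a map $\rho$ from $\mathcal N$ to a finite extension of $\C(\xi,t)$, because $V_K$ is algebraic. By simplicity, $\rho$ is injective. Expand all conjugates of algebraic functions in Puiseux series in $s$ over the algebraic closure $\Bbbk$ of $\C(\xi)$. Consider the functions for which none of these series contains a negative \emph{integer} power of $s$. They are preserved by differentiation and by multiplication by polynomials, and they include $P^l\rho(\omega)$ for large $l$. By simplicity again, they include $\rho(\omega)$.

The $\Bbbk$-span of the conjugates of $\rho(\omega)$ therefore has a basis with distinct leading exponents $\alpha_1,\ldots,\alpha_r$, all different from $-1$. Let $L_0$ be the monic operator of order $r$ in $\partial_t$ with this space of solutions. Its coefficients are Galois invariant, so they lie in $\C(\xi,t)$. By Cramer's rule, $s^rL_0$ is a polynomial in $s\partial_s$ whose coefficients are regular at $s=0$, and at $s=0$ it reduces to $\prod_j(s\partial_s-\alpha_j)$. Thus $L=qP^rL_0$ has polynomial coefficients for some polynomial $q$ prime to $P$, the coefficient of $\partial_t^j$ being divisible by $P^j$. Since $s\partial_s\delta=-\delta$, the coefficient of $\delta(s)$ in $L\mathcal R\omega$ is
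$$c\,q\,(P/s)^r\big|_{s=0}\prod_j(-1-\alpha_j)\not\equiv0.$$
On the other hand, $L\mathcal R\omega=\mathcal R\omega'$ for some $\omega'\in\mathcal N$, and $\rho(\omega')=L\rho(\omega)=0$. Hence $\omega'=0$, a contradiction.
\end{proof}

In particular, algebraic integrability is a projectively invariant property of the individual components of the boundary.

\subsection{Passing to the dual hypersurface}

\begin{proposition}\label{prop:dual}
Let $K\subset\R^{2k+1}$ be algebraically integrable, with connected boundary $M$ and equation $F$. Then $M$ is hyperbolic, and the form $P$ in \eqref{eq:product} is the equation of $Y$. The module $\mathcal L_P$ is the Fourier transform of $\mathcal L_F$, the form $P$ is admissible, and $P(\partial)^{k+1}\log F=0$.
\end{proposition}

\begin{proof}
Since $\partial_d\ind_C$ is torsion, Lemmas~\ref{lem:moments} and~\ref{lem:hyperbolic} apply to $\mu=\partial_d\ind_K$ with $r=d-1$. By \eqref{eq:product}, each irreducible factor of $P$ vanishes on an open set of tangent hyperplanes of $M$. So $P$ is the equation of $Y$, and the denominator of $G_{d-1}$ is a power of $P$.

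Take $W$ as in the previous proof. There $\mathcal R(\partial_d\ind_C)$ is a constant multiple of the jump of $G_{d-1}$ across the real $t$-axis. Up to a constant, this jump is the image of $G_{d-1}$ under the map \eqref{eq:jump} written for $P$. Hence $\mathcal R$ identifies the Fourier transform of $\mathcal L_F$ with a simple submodule of $\C[\zeta,1/P]/\C[\zeta]$, which must be $\mathcal L_P$. Every element of $\mathcal L_F$ is annihilated by a power of $F$, so $P$ is admissible.

Finally, $\mathcal R\ind_C$ has the form \eqref{eq:layers} with $m=k$ and $b=0$. Therefore $P(\partial)^{k+1}\partial_i\log F$ is a polynomial for each $i$. The function $P(\partial)^{k+1}\log F$ is homogeneous of negative degree, so it vanishes.
\end{proof}

\begin{remark}
If $M$ is homeomorphic to a sphere, then $\deg P=2$, so $M$ is an ellipsoid. This recovers Theorem~\ref{thm:shan}. It also settles $d=3$, since a closed connected surface carrying a Morse function without saddles is a sphere.
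\end{remark}

\subsection{Bounding the degree}

The next lemma is the source of finiteness. We will need it again in the proof of Theorem~\ref{thm:B}.

\begin{lemma}\label{lem:order}
Let $F$ be a real admissible form. Suppose that $\{F=0\}\cap\R^d$ contains a germ of an analytic hypersurface $S$ whose second fundamental form at a point $p$ is definite. If a complex polynomial $\phi$ of degree at most $j$ is not identically zero on $S$, then $\phi|_S$ vanishes at $p$ to order at most $2j+(d-1)/2$. Consequently, $\deg F\leq2^{d-1}$.
\end{lemma}

\begin{proof}
Taking the real or the imaginary part, we may assume that $\phi$ is real. In suitable affine coordinates $p=0$ and $S$ is the graph $x_d=f(y)$ of a function with a non-degenerate minimum at $0$. For $\xi$ close to the last basis vector $e_d$ and small $t$, put
$$I(\xi,t)=\int_{\{\xi\cdot(y,f(y))\leq t\}}\phi(y,f(y))^2\;\mathrm dy.$$
Let $C$ be the cone over the epigraph of $f$, and homogenize $\phi$ to degree $j$. The distribution $\omega=\phi^2\partial_d\ind_C$ has degree $2j-1$ and is torsion by Lemma~\ref{lem:real}. So a non-zero polynomial annihilates $\mathcal R\omega=\pm\partial_t^{d+2j}I$. The function $I$ is smooth where the hyperplane is transversal to $S$, and there this derivative must vanish. Thus, for small $t>0$, $I(e_d,t)$ is a polynomial of degree at most $d-1+2j$.

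If $\phi|_S$ vanishes to order exactly $r$, then the positivity of the integrand gives
$$I(e_d,t)\sim c\,t^{r+(d-1)/2},\qquad c>0.$$
The order of vanishing of a non-zero polynomial cannot exceed its degree, so $r\leq2j+(d-1)/2$.

The last step is the classical dimension count used by Siegel for fields of meromorphic functions. The restriction to $S$ of a polynomial of degree at most $j$ is determined by its Taylor polynomial of order $2j+d$ in $d-1$ variables. Hence for large $j$
$$\binom{j+d}{d}-\binom{j-\deg F+d}{d}\leq\binom{2j+2d-1}{d-1}.$$
Comparing the coefficients of $j^{d-1}$ gives $\deg F\leq2^{d-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The condition is sufficient by Proposition~\ref{prop:criterion}. Conversely, let $M$ be a component of the boundary of an algebraically integrable body. By the same proposition, its equation $F$ is admissible and the body bounded by $M$ is algebraically integrable. By Proposition~\ref{prop:dual}, $P$ is admissible as well.

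Since $M$ is compact, it contains the graph of a function $f$ with positive definite Hessian. In an affine chart, $\{P=0\}$ contains the graph of the Legendre transform of $f$. So Lemma~\ref{lem:order} applies to both forms and gives $\deg F\leq2^{d-1}$ and $\deg P\leq2^{d-1}$. The second inequality is the bound on the Betti numbers. It also shows that $P^{k+1}$ has degree at most $(d+1)2^{d-2}$, so the relation $P(\partial)^{k+1}\log F=0$, differentiated further if necessary, is the required linear dependence.

By Hardt's triviality theorem \cite[\S9.3]{BCR}, the pairs $(\R^d,\{F=0\})$ with $\deg F\leq2^{d-1}$ fall into finitely many homeomorphism types. The body bounded by $M$ is the closure of a union of components of $\{F\neq0\}$. This proves the last assertion.
\end{proof}

\begin{remark}
Let $K\subset\{x_1>0\}$ be algebraically integrable with connected boundary, and put
$$K'=\{(y,x')\in\R^3\times\R^{d-1}:(|y|,x')\in K\}.$$
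By the theorem of Archimedes,
$$\partial_t(\ind_{K'})_{(\eta,\xi')}=\frac{2\pi}{|\eta|}\Bigl((x_1\ind_K)_{(-|\eta|,\xi')}-(x_1\ind_K)_{(|\eta|,\xi')}\Bigr).$$
Since $x_1\ind_C$ is torsion, the right-hand side is piecewise polynomial for almost all directions. By Lemma~\ref{lem:moments}, $K'$ is algebraically integrable. Its boundary is $\Sp^2\times\partial K$. Iterating, in the spirit of \cite{Vas20}, we obtain $(\Sp^2)^k\subset\R^{2k+1}$, whose total Betti number is $2^k$.
\end{remark}

\section{Proof of the classification theorem}

We will use Kuiper's method of top-sets (see \cite{CR}). If an affine function $\zeta$ has minimum $0$ on $M$, its \emph{top-set} is $M\cap\{\zeta=0\}$.

\begin{lemma}\label{lem:top}
Let $M\subset\R^n$ be hyperbolic.
\begin{enumerate}
\item A non-empty intersection of $M$ with a closed half-space is connected. Over any field, its homology vanishes in odd degrees and injects into that of $M$.
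\item If $\zeta$ has top-set $T$, then $0$ is a root of $\lambda\mapsto P(\zeta-\lambda)$ of multiplicity $\chi(T)$.
\item If $\chi(T)=2$, then near $\zeta$ the form $P$ is a unit times $(\zeta_0+m(\xi))^2-\Delta(\xi)$, with $m$ and $\Delta\geq0$ analytic. The set $\conv T$ is a solid ellipsoid, and its dimension is the rank of the Hessian of $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $\varepsilon>0$, the set $M\cap\{\zeta\leq0\}$ is a deformation retract of $M\cap\{\zeta\leq\varepsilon\}$. The latter is isotopic to a sublevel set of a nearby affine Morse function, all of whose indices are even. This gives (1). The number of critical points in that sublevel set is its Euler characteristic, so (2) follows from \eqref{eq:product} by continuity.

The factorization in (3) is the Weierstrass preparation theorem, and $\Delta\geq0$ because the roots are real. It gives $\min_M\xi\cdot x=m-\sqrt\Delta$. Taking one-sided derivatives in a direction $\eta$, we get
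$$\min_T\eta\cdot x=\mathrm dm(\eta)-\sqrt{\tfrac12\mathrm{Hess}\,\Delta(\eta,\eta)},$$
which describes an ellipsoid of the stated dimension.
\end{proof}

By Proposition~\ref{prop:criterion}, it suffices to prove Theorem~\ref{thm:B} when $M=\partial K$ is connected. We first check the cyclides. For the converse, we find a curve of hyperplanes touching $M$ along ellipsoids, and show that these hyperplanes cut $X$ into two conjugate pieces. This produces a hidden sixth coordinate on $M$, with which $M$ becomes a product of two spheres.

\subsection{Checking the cyclides}

After rescaling the two factors, a projective image $M\subset\R^5$ of a cyclide is obtained from $\{(1,v,u):|v|=|u|=1\}$ by projectivizing a linear surjection $\Lambda:\R^7\to\R^6$. The kernel of $\Lambda$ is spanned by a vector $(1,p',p'')$ with, say, $|p''|<1<|p'|$. The zeroth component of $\Lambda$ has constant sign on $\Sp^2\times\Sp^2$, hence on its convex hull. So the projection extends to a map $\mathbb B^3\times\Sp^2\to\R^5$, which has degree $\pm1$ over the interior of $K$ and degree $0$ outside $K$. A change of variables gives
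$$\int_K\frac{\mathrm dx}{\zeta(x)^6}=c\int_{\mathbb B^3\times\Sp^2}\frac{(1-u\cdot p'')\;\mathrm dv\,\mathrm du}{\bigl(\zeta\cdot\Lambda(1,v,u)\bigr)^6}.$$
By the theorem of Archimedes, a generic projection of the measure $(1-u\cdot p'')\,\mathrm dv\,\mathrm du$ to a line is the convolution of a quadratic polynomial on an interval with a linear polynomial on an interval. It is piecewise polynomial of degree at most $4$. By Lemma~\ref{lem:moments} the right-hand side is rational, and by the same lemma $K$ is algebraically integrable.

\subsection{Finding a family of ellipsoids}

From now on, $K\subset\R^5$ is algebraically integrable and $M=\partial K$ is connected and is not an ellipsoid. By the remark after Proposition~\ref{prop:dual}, $K$ is not convex.

A top-set is a compact real analytic set, so it has a non-zero fundamental class modulo $2$ \cite{BH}. By Lemma~\ref{lem:top}(1), it is either a point or has dimension $2$. Put $M_+=M\cap\partial\conv M$. If a top-set is a point, then by Lemma~\ref{lem:top}(2) the function $h(\xi)=\min_M\xi\cdot x$ is analytic near the corresponding direction. Then $\nabla h$ is a local inverse of the Gauss map, and the point is interior to $M_+$ in $M$.

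The closed semialgebraic set $M_+\neq M$ has interior points, so its frontier has dimension $3$. This frontier is covered by two-dimensional top-sets, of which there must be infinitely many. We can therefore choose an open analytic semialgebraic arc of pairwise non-proportional affine functions $\zeta_\theta\geq0$ on $M$, with two-dimensional top-sets $T_\theta$, such that $\zeta_\theta$ and $\dot\zeta_\theta$ have independent linear parts.

\begin{claim}\label{clm:two}
We have $\chi(T_\theta)=2$, and $\conv T_\theta$ is three-dimensional.
\end{claim}

\begin{proof}
Write $T=T_\theta$, $\zeta=\zeta_\theta$ and $y=\dot\zeta_\theta$. Since $\zeta_{\theta'}\geq0$ for nearby $\theta'$, Taylor's formula gives $\zeta\geq cy^2$ on $M$ with $c>0$. So $T$ lies in the three-dimensional space $\{\zeta=y=0\}$, whose coordinates we denote by $u$. Near a point of $T$, the hypersurface $M$ is a graph $\zeta=f(y,u)$ with $f_{yy}>0$. The function $f_0(u)=\min_yf(y,u)$ is analytic and has zero set $T$. Wherever its Hessian is non-degenerate, it has the same index as the Hessian of $f$, which is even.

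Near a general point of the two-dimensional part of $T$, we can write $f_0=g^{2r}$ with $\mathrm dg\neq0$. Then
$$\mathrm{Hess}\,f_0=2rg^{2r-2}\bigl((2r-1)\,\mathrm dg^2+g\,\mathrm{Hess}\,g\bigr).$$
If $T$ had negative curvature there, this form would have index $1$ for small $g\neq0$. The curvature cannot vanish on an open set either. Indeed, $T$ would then contain a segment, and by analyticity the compact set $M$ would contain a line. So the curvature is positive at a general point, which is thus a strict local minimum of some affine function $\eta$ on $T$. Normalize $\eta$ to vanish at this point. The set
$$T\cap\{\eta\leq0\}=\bigcap_{n\geq1}M\cap\{n\zeta+\eta\leq0\}$$
is a decreasing intersection of connected compact sets, so the minimum is global.

We conclude that the two-dimensional part of $T$ lies on the boundary of the three-dimensional convex set $\conv T$. Hence $H_2(T;\mathbb Z/2)=\mathbb Z/2$ and $\chi(T)=2$.
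\end{proof}

Apply Lemma~\ref{lem:top}(3). The function $\Delta$ has a Hessian of rank $3$ and vanishes on the two-dimensional cone over our arc. By the Morse--Bott lemma, there are real analytic coordinates $z_0,\ldots,z_5$ near $\zeta_\theta$ in which
\begin{equation}\label{eq:node}
\{P=0\}=\{z_0^2=z_1^2+z_2^2+z_3^2\}.
\end{equation}
Over a neighborhood of $\zeta_\theta$, the conormal variety is therefore the blow-up of the singular curve of $Y$. It is smooth there. Its fiber over $\zeta_\theta$ is a smooth quadric surface $Q_\theta\subset X$, along which the projection to $Y$ has rank $2$. Since $T_\theta\subset Q_\theta$, the top-set $T_\theta$ is an ellipsoid and $Q_\theta$ is its complexification.

Let $\tilde X$ be the normalization of $X$, and let $\sigma$ denote complex conjugation. The complexification of each germ of $M$ is a smooth branch of $X$, so $M$ lifts to the smooth locus of $\tilde X$. Let $U$ be the Zariski open set where the conormal variety is smooth and is immersed in $\C\mathbb P^5$ by its projection to $X$. By Zariski's main theorem, $U$ is an open subset of $\tilde X$. It contains $T_\theta$, because at these points the conormal variety is smooth and so coincides with the lift of the branch through $M$. In particular, the Gauss map of $M$ has rank $2$ along $T_\theta$. Near each point of $T_\theta$ there are thus analytic coordinates on $M$ in which
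\begin{equation}\label{eq:bott}
\zeta_\theta=y_1^2+y_2^2.
\end{equation}

\subsection{Splitting the hyperplane sections}

By \eqref{eq:bott}, the divisor $\{\zeta_\theta=0\}$ has two local branches along $T_\theta$. We show that they remain separate globally.

\begin{claim}\label{clm:split}
The set $D_\theta=\{\zeta_\theta=0\}\subset\tilde X$ has exactly two irreducible components $D_\theta^+$ and $D_\theta^-$, and $\sigma$ interchanges them.
\end{claim}

\begin{proof}
Let $\mathcal I$ be the intersection complex of $X$, and $\mathcal J$ that of the cone $\{P=0\}\subset\C^6$. For $\zeta\in\R^6$, put $H_\zeta=\{\zeta=0\}\subseteq\C\mathbb P^5$, so that $H_0$ is the whole space. We first construct, for $j\geq0$, an exact sequence
\begin{equation}\label{eq:stalk}
0\to\mathcal H^j(\mathcal J)_\zeta\to H^{j+4}(H_\zeta,\mathcal I)\to IH^{j+6}(X)\to0.
\end{equation}

By Proposition~\ref{prop:dual} and Theorems~\ref{thm:simple} and~\ref{thm:fourier}, the stalk on the left is the group $H_c^{j+6}$ of $\{\mathrm{Re}\,\zeta(\x)\leq0\}$ with coefficients in the intersection complex of the cone over $X$. The stalk of that complex at the vertex lives in degrees at most $4$, so we may delete the vertex. We get $H^{j+5}(S_\zeta,\pi^*\mathcal I)$, where $S_\zeta=\Sp^{11}\cap\{\mathrm{Re}\,\zeta(\x)\leq0\}$ and $\pi:S_\zeta\to\C\mathbb P^5$ is the projection. The fibers of $\pi$ are circles over $H_\zeta$ and closed arcs elsewhere. This gives the Gysin sequence
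$$H^{j+3}(H_\zeta,\mathcal I)\to IH^{j+5}(X)\to H^{j+5}(S_\zeta,\pi^*\mathcal I)\to H^{j+4}(H_\zeta,\mathcal I)\to IH^{j+6}(X).$$
Comparison with the case $\zeta=0$ shows that the outer arrows, preceded by restriction from $X$ to $H_\zeta$, are multiplication by the hyperplane class up to sign. They are surjective by the hard Lefschetz theorem, which proves \eqref{eq:stalk}.

The first map in \eqref{eq:stalk} commutes with $\sigma$ up to a factor independent of $j$ and $\zeta$. Indeed, the Fourier--Sato transform commutes with $\sigma$, any two isomorphisms $\sigma^*\mathcal J\to\mathcal J$ are proportional by simplicity, and $\sigma$ reverses all the circles. To find the factor, take $j=0$ and $\zeta=0$. The stalk is then $\C$ with trivial action, and its image is the primitive part of $IH^4(X)$. The class of $M$ is primitive because $M$ misses the hyperplane at infinity. It is non-zero because its self-intersection is $\pm\chi(M)$. It is invariant because $\sigma$ fixes $M$ and preserves the orientation of $\tilde X$. So the factor is $1$.

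Now take $j=2$ and $\zeta=\zeta_\theta$. By \eqref{eq:node}, the stalk is the second cohomology of a quadric surface modulo the hyperplane class. It is one-dimensional and is spanned by the invariant class of the sphere of real points. Hence $H^6(H_\zeta,\mathcal I)$ has dimension $2$ and contains a non-zero invariant vector.

The complex $\mathcal I$ is the direct image of the intersection complex of $\tilde X$, so there is a natural map $H^6(D_\theta,\C)\to H^6(H_\zeta,\mathcal I)$. It is surjective because $\mathcal H^i(\mathcal I)$ is supported in dimension at most $3-i$ for $i\geq1$. It is injective because, by the decomposition theorem, the pull-back to the preimage of $D_\theta$ in a resolution factors through it, and this pull-back is injective on top cohomology. Thus $D_\theta$ has two components. On the top cohomology of a $\sigma$-stable component, of complex dimension $3$, conjugation acts by $-1$. So the two components are interchanged.
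\end{proof}

\subsection{Lifting to six dimensions}

\begin{claim}\label{clm:plane}
The hyperplanes $\zeta_\theta$ lie on an irreducible real plane curve $Z$ of degree at least $2$.
\end{claim}

\begin{proof}
Fix $\theta$ and let $\theta'>\theta$. A point of $M$ has only one tangent hyperplane, so $\zeta_{\theta'}>0$ on $T_\theta$. Hence $\gamma=Q_\theta\cap\{\zeta_{\theta'}=0\}$ is a real conic without real points, and in particular it is irreducible. Suppose that it meets $U$. Then $\gamma\cap U$ lies in one component of $D_{\theta'}$, and by conjugation in both. Its points are singular points of $D_{\theta'}$, so the tangent hyperplane there is $\zeta_{\theta'}$. But on $Q_\theta$ the tangent hyperplane is $\zeta_\theta$.

Therefore $\gamma$ is one of the finitely many curves in $Q_\theta\setminus U$, and by continuity it does not depend on $\theta'$. So the arc lies in the three-dimensional space of linear forms vanishing on $\gamma$. It does not lie in a two-dimensional subspace, since otherwise $\zeta_{\theta'}$ would be a combination of $\zeta_\theta$ and $\dot\zeta_\theta$ and would vanish on $T_\theta$.
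\end{proof}

The sum of two distinct functions $\zeta_\theta$ is positive on $M$. After a projective transformation, we may therefore assume that the $\zeta_\theta$ span the same space as $x_0,x_1,x_2$.

\begin{claim}\label{clm:conic}
The curve $Z$ is a conic, and the equation of its dual conic is a square in the function field $\C(X)$.
\end{claim}

\begin{proof}
Consider $\Gamma=\{(\x,\zeta)\in\tilde X\times Z:\zeta(\x)=0\}$. All its components have dimension $4$. They dominate $Z$ because $X$ is not a hyperplane. They dominate $\tilde X$ because the hyperplanes of $Z$ have only a plane in common. By Claim~\ref{clm:split}, there are at most two components.

Suppose that $\Gamma$ is irreducible. Then monodromy over $Z$ interchanges $D_\theta^+$ and $D_\theta^-$ for a general $\theta$, so they are homologous. By Lemma~\ref{lem:top}(1), some $2$-cycle in $M$ has non-zero intersection number with $T_\theta$. By \eqref{eq:bott}, the divisors $D_\theta^\pm$ are locally given by $y_1\pm iy_2=0$. They meet $M$ transversally along $T_\theta$, with opposite coorientations. So their intersection numbers with this cycle are opposite and non-zero, a contradiction.

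Thus $\Gamma$ has two components, interchanged by $\sigma$. They have the same degree $a$ over $\tilde X$, and $\deg Z=2a$. Let $\Omega$ be the field generated over $\C(x_1,x_2)$ by the points where $Z$ meets the generic line $\zeta_0+\zeta_1x_1+\zeta_2x_2=0$. By the uniform position theorem \cite[Chapter~III, \S1]{ACGH}, its Galois group is the full symmetric group on these $2a$ points. Over $\C(X)$ the points fall into two orbits of size $a$. Hence
$$e=[\Omega\cap\C(X):\C(x_1,x_2)]\geq\binom{2a}{a}.$$

Let $g$ be a primitive element of this extension, and let $\psi$ be a common denominator of $g,\ldots,g^{e-1}$. The functions
$$\psi\sum_{i<e}p_i(x_1,x_2)\,g^i,\qquad\deg p_i\leq j,$$
form a space of dimension $e\binom{j+2}{2}$, and they are restrictions to $M$ of polynomials of degree $j+O(1)$. Choose a general point of $M$ with definite second fundamental form. Near it, $g$ is an analytic function of $(x_1,x_2)$, so vanishing to order $r$ imposes at most $\binom{r+1}{2}$ conditions. Lemma~\ref{lem:order} gives $e\binom{j+2}{2}\leq\binom{2j+O(1)}{2}$, that is, $e\leq4$. Therefore $a=1$ and $\Omega\subseteq\C(X)$. The field $\Omega$ is generated by the square root of the equation of the dual conic.
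\end{proof}

Choose the basis $x_0,x_1,x_2$ and the parameter $\theta$ so that $\zeta_\theta$ is a positive multiple of $x_0-x_1\cos\theta-x_2\sin\theta$. By Claim~\ref{clm:conic}, there is a rational function $w$ of degree $1$ on the cone over $X$ with
$$w^2=x_0^2-x_1^2-x_2^2.$$
It is regular on the normalization, hence analytic on $M$. The inequalities $\zeta_\theta\geq0$ show that the right-hand side is non-negative near $T_\theta$. So $w$ is real there, and therefore on all of $M$. Since $x_0,x_1,x_2$ have no common zero on $M$, we get $x_0>0$ on $M$, and we may again work in the chart $x_0=1$. Put $v=(x_1,x_2,w)$ and $u=(x_3,x_4,x_5)$. We have lifted $M$ to a submanifold
$$M'\subset\Sp^2\times\R^3\subset\R^6.$$

\begin{claim}\label{clm:lift}
The submanifold $M'$ is hyperbolic.
\end{claim}

\begin{proof}
Let $\psi$ be a real denominator of $w$, and put $\mu=\psi\,\partial_5\ind_K$. There is an integer $c$ such that, for every $j$, $\psi w^j$ agrees on $M$ with a polynomial $\phi_j$ of degree at most $j+c$. The distribution $\phi_j\partial_5\ind_C$, homogenized to degree $j+c-1$, is torsion. With $r=c+4$, it follows that $\partial_t^{r+j}(w^j\mu)_\xi$ vanishes at all regular values.

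Let $B(\xi,\tau,t)$ be the density of the image of $\mu$ under $\xi\cdot x+\tau w$. It is analytic at regular values, and there
$$\partial_\tau^j\partial_t^rB(\xi,0,t)=(-1)^j\partial_t^{r+j}(w^j\mu)_\xi=0\qquad\text{for all }j.$$
For $(\xi,\tau)$ near a point $(\xi_0,0)$ with $\xi_0$ generic, the critical values stay distinct. By analytic continuation, $\partial_t^rB$ vanishes between them. Lemmas~\ref{lem:moments} and~\ref{lem:hyperbolic} now apply to $M'$.
\end{proof}

\subsection{Identifying the lift}

Put $v_\theta=(\cos\theta,\sin\theta,0)$. On $M'$ the function $\zeta_\theta$ is proportional to $|v-v_\theta|^2$, so by \eqref{eq:bott} the map $v:M'\to\Sp^2$ is a submersion along $T_\theta$. For $v$ in a small disc around $v_\theta$, the fiber $E_v\subset\R^3$ is therefore a smooth sphere of positive curvature. It is also a top-set of $M'$, since $v$ is an exposed point of $\Sp^2$. By Claim~\ref{clm:lift} and Lemma~\ref{lem:top}(3), $E_v$ is an ellipsoid. Write its support function as
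$$h(v,\eta)=m(v)\cdot\eta+\sqrt{q_v(\eta)}.$$

Fix $\eta\neq0$ and a point $v_0$ of the disc, and let $\nabla$ denote covariant differentiation on $\Sp^2$. For $\lambda\in\R$ put $\xi=\lambda v_0-\nabla h(v_0,\eta)$. The function $\xi\cdot v+\eta\cdot u$ on $M'$ has a critical point at the point of $E_{v_0}$ where $\eta\cdot u$ is largest. Its Hessian there is the direct sum of a negative definite form of rank $2$ and of $\nabla^2h-\lambda\,\mathrm{Id}$. If $\nabla^2h$ had distinct eigenvalues, a value of $\lambda$ between them would give index $3$. Hence $\nabla^2h=\kappa\,\mathrm{Id}$ for some function $\kappa$.

The $\R^3$-valued function $\nabla h-\kappa v$ then has differential $-v\,\mathrm d(h+\kappa)$. This form is closed only if $\mathrm d(h+\kappa)=0$. So $h+\kappa$ and $\nabla h-\kappa v$ are constant, which means that $h$ is affine in $v$. Separating the parts odd and even in $\eta$, we see that $m(v)$ and $\sqrt{q_v(\eta)}$ are both affine in $v$. In particular, the functions $\sqrt{q_v}$ span a finite-dimensional space. Square roots of pairwise non-proportional irreducible polynomials are linearly independent. By continuity all $q_v$ are therefore proportional, and $\sqrt{q_v}=\ell(v)\sqrt q$ for an affine function $\ell$.

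After an affine change of $\R^6$ that preserves $v$, an open part of $M'$ satisfies $|u|=\ell(v)$. By analyticity,
$$M'\subseteq\Sigma=\{(v,u):|v|=1,\ |u|^2=\ell(v)^2\}.$$
The set $\Sigma\cap\{\ell>0\}$ is a connected four-dimensional manifold, and its intersection with $M'$ is non-empty, open and closed in it. So it lies in $M'$. If $\ell$ had a zero on $\Sp^2$, the top-set over that zero would be a point, while arbitrarily close top-sets would be spheres. By Lemma~\ref{lem:top}(2), a simple root would be a limit of double roots, which is impossible. Thus $\ell>0$ on $\Sp^2$ and $M'=\Sigma$. A Lorentz transformation of $(x_0,v)$ and a dilation of $u$ now turn $\ell$ into $x_0$, and $M'$ into $\Sp^2\times\Sp^2$.

In these coordinates, forgetting $w$ is the projection from a real point $p=(p_0,p',p'')$, and $|p'|>|p_0|$ because the $w$-axis is spacelike. If also $|p''|\geq|p_0|$, there would be unit vectors $v,u$ with $v\cdot p'=u\cdot p''=p_0$. Then $p$ would lie in the projective tangent space at $(v,u)$, and the projection would not be an immersion. So we may take $p_0=1$ and $|p''|<1<|p'|$. Choose $r\in(0,1)$ with
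$$r^2|p'|^2+(1-r^2)|p''|^2=1,$$
and rescale $v$ by $r$ and $u$ by $\sqrt{1-r^2}$. Both $p$ and the product of spheres then lie on $\Sp^5$, so the projection from $p$ is stereographic up to a projective transformation of the target. Hence $M$ is a projective image of a Dupin cyclide of type $(2,2)$. Since ellipsoids in $\R^5$ are algebraically integrable, this concludes the proof of Theorem~\ref{thm:B}.\qed

\begin{thebibliography}{99}

\bibitem{Agr} M. Agranovsky, \emph{On polynomially integrable domains in Euclidean spaces}, in: Complex Analysis and Dynamical Systems, Birkh\"auser, 2018; arXiv:1701.05551.

\bibitem{ABKVY} M. Agranovsky, J. Boman, A. Koldobsky, V. Vassiliev, and V. Yaskin, \emph{Algebraically integrable bodies and related properties of the Radon transform}, arXiv:2212.07510.

\bibitem{ACGH} E. Arbarello, M. Cornalba, P. Griffiths, and J. Harris, \emph{Geometry of Algebraic Curves I}, Springer, 1985.

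\bibitem{Arn} V. I. Arnold, \emph{Arnold's Problems}, Springer and Phasis, 2004.

\bibitem{AV} V. I. Arnold and V. A. Vassiliev, \emph{Newton's Principia read 300 years later}, Notices Amer. Math. Soc. \textbf{36} (1989), 1148--1154.

\bibitem{Art} N. M. Artemov, \emph{Ramification of the volume function close to asymptotic hyperplanes. Monodromy of boundary singularities}, arXiv:2610.05082.

\bibitem{BK} D. Barlet and M. Kashiwara, \emph{Le r\'eseau $L^2$ d'un syst\`eme holonome r\'egulier}, Invent. Math. \textbf{86} (1986), 35--62.

\bibitem{BBD} A. Beilinson, J. Bernstein, and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem{BCR} J. Bochnak, M. Coste, and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{Bom} J. Boman, \emph{A hypersurface containing the support of a Radon transform must be an ellipsoid. I}, arXiv:1910.01725.

\bibitem{BH} A. Borel and A. Haefliger, \emph{La classe d'homologie fondamentale d'un espace analytique}, Bull. Soc. Math. France \textbf{89} (1961), 461--513.

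\bibitem{Bry85} J.-L. Brylinski, \emph{La classe fondamentale d'une vari\'et\'e alg\'ebrique engendre le $\mathcal D$-module qui calcule sa cohomologie d'intersection (d'apr\`es Masaki Kashiwara)}, Ast\'erisque \textbf{130} (1985), 260--271.

\bibitem{Bry86} J.-L. Brylinski, \emph{Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques}, Ast\'erisque \textbf{140--141} (1986), 3--134.

\bibitem{CR} T. E. Cecil and P. J. Ryan, \emph{Tight and Taut Immersions of Manifolds}, Pitman, 1985.

\bibitem{HK} R. Hotta and M. Kashiwara, \emph{The invariant holonomic system on a semisimple Lie algebra}, Invent. Math. \textbf{75} (1984), 327--358.

\bibitem{KMY} A. Koldobsky, A. Merkurjev, and V. Yaskin, \emph{On polynomially integrable convex bodies}, Adv. Math. \textbf{320} (2017), 876--886.

\bibitem{New} I. Newton, \emph{Philosophiae Naturalis Principia Mathematica}, London, 1687.

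\bibitem{Sha} J. Shan, \emph{Algebraically integrable smooth convex bodies}, arXiv:2610.19660.

\bibitem{Tor} T. Torrelli, \emph{Intersection homology $\mathcal D$-module and Bernstein polynomials associated with a complete intersection}, Publ. RIMS \textbf{45} (2009), 645--660.

\bibitem{Vas15} V. A. Vassiliev, \emph{Newton's lemma XXVIII on integrable ovals in higher dimensions and reflection groups}, Bull. London Math. Soc. \textbf{47} (2015), 290--300.

\bibitem{Vas20} V. A. Vassiliev, \emph{Algebroidally integrable bodies}, Arnold Math. J. \textbf{6} (2020), 291--309.

\bibitem{YZ} V. Yaskin and B. Zawalski, \emph{On separably integrable symmetric convex bodies}, arXiv preprint, June 2023.

\end{thebibliography}

\end{document}
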